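# The classification problem for free Bogoljubov crossed products by the integers has maximal complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We associate with every separable Banach space an orthogonal representation of $\mathbb Z$, in such a way that two Banach spaces are linearly isometric if and only if the resulting free Bogoljubov crossed products are isomorphic. It follows that isomorphism of free Bogoljubov crossed products by the integers is a complete orbit equivalence relation. So classifying them is exactly as hard as classifying all von Neumann algebras with separable predual. The same holds for the continuous cores of a family of free Araki–Woods factors which are themselves classified by a measure class on the real line.

## 1 Introduction

An orthogonal representation $(\pi,H)$ of $\mathbb Z$ induces a trace preserving automorphism of Voiculescu's free Gaussian algebra $\Gamma(H)''$ [VDN92]. The crossed product $M_\pi=\Gamma(H)''\rtimes\mathbb Z$ is called a *free Bogoljubov crossed product*. These algebras appeared in [Shl99], and they provided strongly solid factors that are not free group factors in [HS11]. They are the tracial counterparts of the continuous cores of Shlyakhtenko's *free Araki–Woods factors* [Shl97, Shl98].

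The representation $\pi$ is described by a measure class on the circle and a multiplicity function. It is natural to look for a complete isomorphism invariant of $M_\pi$ of the same kind. Shlyakhtenko asked whether $\bigoplus_{n\ge1}\pi^{\otimes n}$, up to amplification, is such an invariant. Raum [Rau12] showed that it is not, and began a systematic study of the classification problem. He proved isomorphism results for almost periodic representations and separated several classes of representations by means of the $\mathrm L\mathbb Z$-bimodule $\mathrm L^2(M_\pi)$. He also pointed out that further progress was held back by a lack of invariants for bimodules over abelian von Neumann algebras.

Later results support the hope for a spectral classification. Houdayer, Shlyakhtenko and Vaes classified a large family of free Araki–Woods factors by a measure class [HSV19]. The isomorphism of the free group factors [Ope26] settles the periodic case of [Rau12, Theorem 4.3]. Chakraborty determined which free Araki–Woods factors have a stabilised free group factor as their core [Cha26], and Chakraborty and Novac found a continuum of free Araki–Woods factors with the same core [CN26].

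The difficulty of a classification problem is measured by *Borel reducibility*. An orbit equivalence relation of a Polish group action is *complete* if all such relations are Borel reducible to it. Examples are linear isometry of separable Banach spaces [Mel07] and isomorphism of separable C\*-algebras [Sab16]. Sasyk and Törnquist proved that isomorphism of II$_1$ factors is not Borel, and that isomorphism of von Neumann algebras reduces to an action of the unitary group [ST09]. Free Araki–Woods factors are not classifiable by countable structures [STV19], but this is already true of measure classes, so it does not exclude a spectral classification.

We show that no spectral classification of free Bogoljubov crossed products exists, and we determine the exact complexity of their isomorphism problem. For a symmetric probability measure $\mu$ on the circle, write $M_\mu$ for the crossed product associated with the representation of spectral measure $\mu$ and infinite multiplicity. Call $\mu$ *saturated* if $\mu*\mu\ll\mu$ and $\mu$ has infinitely many atoms. Its atoms then form a group $\Lambda$.

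In Section 3 we extract a new invariant from the bimodule considered in [Rau12]. It is related to Connes' $\tau$-invariant [Con74] and to the generalised characters of a measure [HMP86].

**Theorem A** (See Theorem 3.1). *Let $\mu$ be saturated. Let $Z_\mu$ be the algebra of $\Lambda$-invariant functions in $\mathrm L^\infty(\mu)$, and let $G_\mu$ be the group of unitaries in $Z_\mu$ that are limits in measure of characters. The pair $(Z_\mu,G_\mu)$ is an isomorphism invariant of $M_\mu$.*

In Section 4 we construct a family of measures for which we can classify the crossed products completely.

**Theorem B** (See Theorem 4.6). *There is a Borel map $E\mapsto\mu_E$ from separable real Banach spaces to saturated measures such that $M_{\mu_E}\cong M_{\mu_F}$ if and only if $E$ and $F$ are linearly isometric.*

We write $E=\ell^1/N$ and realise $\ell^1$ as the span of independent Cauchy variables. A dense sequence in $N$ supplies the digits of a random point of the circle, from which $\mu_E$ is built. The group $G_{\mu_E}$ turns out to be $N$, and its weak\* closure remembers the quotient norm. In the other direction, an isometry of Banach spaces gives a permutation of binary digits that identifies the two bimodules. Two ingredients have classical antecedents. Isomorphisms between quotients of $\ell^1$ were lifted to $\ell^1$ by Lindenstrauss and Rosenthal [LR69], and Gao and Pestov realised all abelian Polish groups as quotients of subgroups of the unitary group [GP03].

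Section 5 contains the main consequence.

**Theorem C** (See Theorem 5.1). *Isomorphism of free Bogoljubov crossed products by the integers is a complete orbit equivalence relation. In particular, it is not Borel, and it is Borel bireducible with isomorphism of all von Neumann algebras with separable predual.*

In Section 6 we identify the factors $M_\mu$ with corners of continuous cores. Let $N_\mu$ be the free Araki–Woods factor of infinite multiplicity whose spectral measure class is the periodic lift of $\mu$ to $\mathbb R$.

**Theorem D** (See Theorem 6.1 and Corollary 6.2). *If $\mu$ is saturated, the continuous core of $N_\mu$ is $M_\mu\mathbin{\overline\otimes}\mathcal B(\ell^2)$. Isomorphism of these cores is a complete orbit equivalence relation, although $N_\mu\cong N_{\mu'}$ holds if and only if $\mu$ and $\mu'$ are equivalent.*

All representations that we construct have eigenvectors. We make no claim about the classification problem restricted to mixing representations.

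## 2 Preliminaries

### 2.1 Orthogonal representations of $\mathbb Z$ and bimodules

We write $\mathbb T=\mathbb R/\mathbb Z$, denote its Lebesgue measure by $\lambda$, and put $e_m(x)=e^{2\pi imx}$. The subalgebra $A=\mathrm L\mathbb Z$ of $M_\pi$ is identified with $\mathrm L^\infty(\mathbb T)$. Equivalence of measures is denoted by $\sim$. For a symmetric probability measure $\mu$ on $\mathbb T$, let $\nu_\mu$ be the image of $\lambda\times\mu$ under $(x,t)\mapsto(x,x+t)$. It is invariant under the flip, and both its marginals equal $\lambda$.

If $\mu$ is saturated, its group of atoms $\Lambda$ is dense, so it acts ergodically on $(\mathbb T,\lambda)$. Moreover, $\mu$ is quasi-invariant under $\Lambda$, and $\nu_\mu$ is quasi-invariant under $\Lambda\times\Lambda$.

The *joint spectral measure* of $\pi$ is a symmetric probability measure of the maximal spectral type of $\bigoplus_{n\ge0}\pi^{\otimes n}$. It is saturated as soon as the eigenvalues of the complexification of $\pi$ generate an infinite group. For saturated $\mu$, the joint spectral measure of the representation defining $M_\mu$ is equivalent to $\mu$, and $M_\mu$ is a II$_1$ factor by [Rau12, Corollary 3.10].

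If $\pi$ has joint spectral measure $\mu$, the measure class of the $A$-$A$-bimodule $\mathrm L^2(M_\pi)$ is that of $\nu_\mu$ [Rau12, Section 2.4]. The following theorem, which rests on [HS11, Theorem 3.5], is the only input from deformation/rigidity theory needed for Theorems A, B and C.

**Theorem 2.1** (See Corollary 6.2 of [Rau12]). *Let $\pi,\pi'$ be orthogonal representations of $\mathbb Z$, each having a finite dimensional subrepresentation of dimension at least two. Let $\mu,\mu'$ be their joint spectral measures. If $M_\pi\cong M_{\pi'}$, there are non-negligible Borel sets $Y,Y'\subset\mathbb T$ and a non-singular Borel isomorphism $\theta:Y\to Y'$ such that*
$$(\theta\times\theta)_*(\nu_\mu|_{Y\times Y})\sim\nu_{\mu'}|_{Y'\times Y'}.$$

### 2.2 Operator valued semicircular systems

Let $B\subset P$ be von Neumann algebras with a faithful normal conditional expectation $\mathrm E_B$. A family $(s_k)$ of self-adjoint elements of $P$ is a *$B$-valued semicircular system with covariance $\eta$* if its only non-zero $B$-valued free cumulants are $\mathrm E_B(s_kbs_k)=\eta(b)$. Its members are then free over $B$. The algebra generated by $B$ and the system is determined by $\eta$ and the size of the system [Shl99]. We use the following fact from [NSS02], in which $B\subset D\subset P$ and $\mathrm E_B=\mathrm E_B\circ\mathrm E_D$.

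> $(*)$ A family is $B$-valued semicircular with covariance $\eta$ and free from $D$ over $B$ if and only if it is $D$-valued semicircular with covariance $\eta\circ\mathrm E_B$.

Let $(X,m)$ be a standard $\sigma$-finite measure space. Let $\nu$ be a flip invariant measure on $X\times X$ whose marginal is bounded by a multiple of $m$. Write $\nu=\int\delta_x\times\eta_x\,dm(x)$ and $\eta(a)(x)=\int a\,d\eta_x$. We denote by $\Phi(X,m,\nu)$ the algebra generated by $\mathrm L^\infty(X)$ and a countably infinite semicircular system with covariance $\eta$. Composing $m$ with the conditional expectation gives a trace on it. By [Shl99, Section 7],
$$M_\mu\cong\Phi(\mathbb T,\lambda,\nu_\mu).\tag{2.1}$$
Indeed, take the free Gaussian element associated with the constant function $1$ in each copy of $\mathrm L^2(\mu)$. These elements form an $A$-valued semicircular system whose covariance is convolution by $\mu$.

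The next two lemmas are in the spirit of [Shl99]. We include proofs because we need them for infinite $m$.

**Lemma 2.2.** *If $\nu\sim\nu'$, then $\Phi(X,m,\nu)\cong\Phi(X,m,\nu')$.*

*Proof.* Put $B=\mathrm L^\infty(X)$. It suffices to treat a single semicircular element $s$, by an isomorphism that fixes $B$ and preserves $\mathrm E_B$, and then take free products over $B$.

The algebra $\mathrm W^*(B,s)$ acts on $\mathcal F=\bigoplus_{n\ge0}\mathrm L^2(X^{n+1},\nu_n)$, where $\nu_0=m$ and
$$d\nu_{n+1}(x_0,\dots,x_{n+1})=d\eta_{x_1}(x_0)\,d\nu_n(x_1,\dots,x_{n+1}).$$
Here $B$ acts in the variable $x_0$, and $\mathrm E_B$ is compression to $\mathrm L^2(X)$. For a Borel function $\xi$ on $X\times X$, put $\xi^\sharp(x,y)=\overline{\xi(y,x)}$. Call $\xi$ admissible if $\int(|\xi|^2+|\xi^\sharp|^2)(x,y)\,d\eta_y(x)$ is essentially bounded in $y$. In that case we have bounded operators
$$(\ell(\xi)f)(x_0,\dots,x_{n+1})=\xi(x_0,x_1)f(x_1,\dots,x_{n+1}),\qquad W(\xi)=\ell(\xi)+\ell(\xi^\sharp)^*,$$
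and $s=W(1)$.

We have $W(a\otimes b)=asb$. If $\xi_n\to\xi$ pointwise, dominated by an admissible function, then $W(\xi_n)\to W(\xi)$ weakly. The monotone class theorem and truncation show that $W(\xi)\in\mathrm W^*(B,s)$ for all admissible $\xi$.

Let $h=(d\nu'/d\nu)^{1/2}$, chosen positive and flip invariant. Then $h$ is admissible for $\nu$ and $1/h$ is admissible for $\nu'$. Multiplication by $\prod_jh(x_{j-1},x_j)$ is a unitary $\mathcal F'\to\mathcal F$ commuting with $B$. It conjugates $s'$ to $W(h)$ and $W'(1/h)$ to $s$. This gives the required isomorphism. ∎

**Lemma 2.3.** *Let $Z\subset X\times X$ be a flip invariant Borel set and let $\eta_Z$ be the covariance associated with $\nu|_Z$. Adjoining to $\Phi(X,m,\nu)$ at most countably many semicircular elements with covariance $\eta_Z$, freely over $\mathrm L^\infty(X)$, does not change its isomorphism class.*

*Proof.* Each generator is the sum of $W(1_Z)$ and $W(1_{Z^c})$, and both summands lie in the algebra. They are semicircular with covariances $\eta_Z$ and $\eta_{Z^c}$. They are free because $\ell(1_Z)^*a\,\ell(1_{Z^c})=0$ for all $a\in\mathrm L^\infty(X)$. So $\Phi(X,m,\nu)$ is generated by infinitely many free elements of each of the two kinds. ∎

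### 2.3 Cauchy variables

Let $\omega=(\omega_i)_{i\ge1}$ be independent random variables with density $p(t)=1/(\pi(1+t^2))$, and let $\mathbb P$ be their joint law. We write $\mathbf 1_i$ for the basis vectors of the real space $\ell^1$. For $c\in\ell^1$ put $X(c)=\sum_ic(i)\omega_i$. The map $X$ is linear and continuous for convergence in probability, and $X(c)$ has the law of $\|c\|\omega_1$. Hence
$$\mathbb E\,e^{iX(c)}=e^{-\|c\|},\qquad\mathbb E\,|X(c)|^{1/2}=C\|c\|^{1/2}\tag{2.2}$$
for a finite constant $C$.

**Lemma 2.4.** *Let $(c^n)$ be a sequence in $\ell^1$. If $c^n\to c$ coordinatewise and $\|c^n-c\|\to r<\infty$, then $e^{iX(c^n)}\to e^{-r}e^{iX(c)}$ weakly. If $\|c^n\|\to\infty$, then $e^{iX(c^n)}\to0$ weakly.*

*Proof.* The functions $e^{iX(b)}$, $b\in\ell^1$, span a dense subspace of $\mathrm L^2(\mathbb P)$. For every $b$ we have $\|c^n+b\|\to r+\|c+b\|$ in the first case, and $\|c^n+b\|\to\infty$ in the second. Now apply (2.2). ∎

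**Lemma 2.5.** *Let $T$ be a bounded operator on $\ell^1$ with $T\mathbf 1_i=\mathbf 1_i+h_i$, where $h_i$ is supported on $\{j:j>i\}$ and $\sum_i\|h_i\|^{1/2}<\infty$. There is a probability measure $\mathbb Q\sim\mathbb P$ such that the process $(X(Tc))_{c\in\ell^1}$ has the same law under $\mathbb Q$ as $(X(c))_{c\in\ell^1}$ has under $\mathbb P$.*

*Proof.* The variable $X(h_i)$ depends only on the $\omega_j$ with $j>i$. Put
$$g_i=\frac{p(\omega_i+X(h_i))}{p(\omega_i)},\qquad D_n=g_1\cdots g_n.$$
Integrate successively over $\omega_1,\dots,\omega_n$, using translation invariance of Lebesgue measure. This shows that $\mathbb E(D_n\mid\omega_{n+1},\omega_{n+2},\dots)=1$, and that $X(T\mathbf 1_1),\dots,X(T\mathbf 1_n)$ are independent with density $p$ under $D_n\mathbb P$.

Since $|p'|\le p$, we have $\|p(\cdot+t)-p\|_1\le\min(2,|t|)$. Therefore
$$\|D_n-D_{n-1}\|_1=\mathbb E|g_n-1|\le\mathbb E\min(2,|X(h_n)|)\le\sqrt2\,C\|h_n\|^{1/2}.$$
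So $D_n$ converges in $\mathrm L^1$ to a probability density $D$. Moreover $|\log g_i|\le|X(h_i)|$, which is almost surely summable by (2.2). Hence $D>0$ almost surely.

Under $\mathbb Q=D\mathbb P$, all the $X(T\mathbf 1_i)$ are independent with density $p$. The lemma follows by linearity and continuity in probability. ∎

### 2.4 Borel reducibility

A *Borel reduction* of an equivalence relation $\mathcal R$ to an equivalence relation $\mathcal S$, both on standard Borel spaces, is a Borel map $f$ such that $x\,\mathcal R\,y$ if and only if $f(x)\,\mathcal S\,f(y)$. We call $\mathcal R$ a *complete orbit equivalence relation* if it reduces to the orbit relation of some Borel action of a Polish group, and every such orbit relation reduces to $\mathcal R$.

Separable real Banach spaces are parametrised by the closed subspaces of $C[0,1]$. These, as well as the von Neumann algebras on a separable Hilbert space, carry the Effros Borel structure.

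**Theorem 2.6** (See [Mel07] and [ST09]). *Linear isometry of separable real Banach spaces is a complete orbit equivalence relation. Isomorphism of von Neumann algebras with separable predual is Borel reducible to the orbit relation of an action of the unitary group of $\ell^2$.*

## 3 An invariant for free Bogoljubov crossed products

Let $\mu$ be saturated with group of atoms $\Lambda$. Put $Z_\mu=\mathrm L^\infty(\mathbb T,\mu)^\Lambda$ and $z_\mu=1_{\mathbb T\setminus\Lambda}\in Z_\mu$. Let $G_\mu$ be the group of unitaries of $Z_\mu$ that are limits in $\mu$-measure of characters $e_m$.

**Theorem 3.1.** *Let $\pi,\pi'$ be orthogonal representations of $\mathbb Z$ with saturated joint spectral measures $\mu,\mu'$. If $M_\pi\cong M_{\pi'}$, there is a $*$-isomorphism $\Theta:Z_{\mu'}\to Z_\mu$ with $\Theta(z_{\mu'})=z_\mu$ and $\Theta(G_{\mu'})=G_\mu$.*

*Proof.* Both representations have an eigenvalue different from $\pm1$, so Theorem 2.1 provides a map $\theta:Y\to Y'$. By uniqueness of disintegration,
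$$\theta_*\big((\delta_x*\mu)|_Y\big)\sim(\delta_{\theta(x)}*\mu')|_{Y'}\quad\text{for almost every }x\in Y.$$
Comparing atoms and discarding a null set, we may assume that for $x,y\in Y$ we have $y-x\in\Lambda$ if and only if $\theta(y)-\theta(x)\in\Lambda'$.

The set $Y+\Lambda$ is conull. Choose a Borel map $r:Y+\Lambda\to Y$ that is the identity on $Y$ and satisfies $r(x)-x\in\Lambda$. Put $\psi=\theta\circ r$, and define $\psi'=\theta^{-1}\circ r'$ in the same way. Then $\psi$ maps $\Lambda$-cosets into $\Lambda'$-cosets, and distinct cosets into distinct cosets. Moreover,
$$\psi'\psi(x)\in x+\Lambda,\qquad\psi\psi'(x)\in x+\Lambda'.\tag{3.1}$$
Since $r\times r$ is piecewise a translation by elements of $\Lambda\times\Lambda$, we have $(\psi\times\psi)_*\nu_\mu\ll\nu_{\mu'}$. The same holds for $\psi'$ with $\mu$ and $\mu'$ exchanged.

Let $\chi\in Z_{\mu'}$. The function $(x,t)\mapsto\chi(\psi(x+t)-\psi(x))$ is a well defined element of $\mathrm L^\infty(\lambda\times\mu)$, and it is $\Lambda$-invariant in each variable. By ergodicity it does not depend on $x$. So there is a unique $\Theta(\chi)\in Z_\mu$ with
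$$\Theta(\chi)(t)=\chi(\psi(x+t)-\psi(x))\quad\text{almost everywhere.}$$
The map $\Theta$ is a $*$-homomorphism and $\Theta(z_{\mu'})=z_\mu$. By (3.1), the map constructed from $\psi'$ is its inverse.

Now let $\chi\in G_{\mu'}$, say $e_{m_n}\to\chi$ in $\mu'$-measure, and put $f_n=e_{m_n}\circ\psi$. Then $\overline{f_n(x)}f_n(x+t)\to\Theta(\chi)(t)$ in $(\lambda\times\mu)$-measure. Multiplying by $\overline{\Theta(\chi)}$ and integrating gives
$$\sum_{m\in\mathbb Z}|\hat f_n(m)|^2\int e_m\,\overline{\Theta(\chi)}\,d\mu\longrightarrow1.$$
The weights $|\hat f_n(m)|^2$ sum to $1$. Hence $\sup_m\operatorname{Re}\int e_m\overline{\Theta(\chi)}\,d\mu=1$, which means that $\Theta(\chi)\in G_\mu$. The reverse inclusion follows by symmetry. ∎

**Remark 3.2.** The group $\Lambda$ itself is not an invariant. If $\mu$ is saturated and purely atomic, then $\nu_\mu$ is equivalent to the counting measure on the orbit relation of $\Lambda$. All these relations are isomorphic by [CFW81], so $M_\mu$ does not depend on $\Lambda$, by Lemma 2.2. Thus Conjecture 4.6 of [Rau12] does not hold as stated.

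## 4 Free Bogoljubov crossed products associated with Banach spaces

From now until the end of this section, $\Lambda$ is the group of dyadic rationals in $\mathbb T$. A sequence in a metric space is called *recurrent* if each of its tails is dense.

### 4.1 Construction of the measures

Let $E$ be a separable real Banach space. Choose a recurrent sequence $(v_i)$ in its closed unit ball, and define $q:\ell^1\to E$ by $q(\mathbf 1_i)=v_i$. Successive approximation gives the following property.

> (Q) For $v\in E$, $n\ge1$ and $\varepsilon>0$, there is $b\in\ell^1$ supported on $\{n,n+1,\dots\}$ with $q(b)=v$ and $\|b\|\le(1+\varepsilon)\|v\|$.

Put $N=\ker q$ and choose a recurrent sequence $(c_k)_{k\ge1}$ in $N$ with $\|c_k\|\le k$.

We cut the binary expansion of a point of $\mathbb T$ into consecutive blocks, the $k$-th of length $k+1$. The last digit of block $k$ has weight $1/Q_k$, where $Q_0=1$ and $Q_k=2^{k+1}Q_{k-1}$. Let $U_1,U_2,\dots$ be uniformly distributed on $[-\frac12,\frac32]$, independent of each other and of $\omega$. Put
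$$a_k=\lfloor X(c_k)+U_k\rfloor,\qquad d=\sum_{k\ge1}\frac{a_k}{Q_k}\in\mathbb T.$$
Since $\mathbb P(|X(c_k)|>k^3)\le k^{-2}$, almost surely $a_k=O(k^3)$, and the series converges.

Given $\omega$, the $a_k$ are independent. The variable $a_k$ has conditional mean $X(c_k)$ and differs from it by at most $\frac32$. It takes some integer value with probability $\frac12$, and an adjacent value with probability at least $\frac14$. Consequently, for $|t|\le\frac12$,
$$|\mathbb E(e^{2\pi ita_k}\mid\omega)|^2\le1-\tfrac14(1-\cos2\pi t)\le1-2t^2.\tag{4.1}$$

The law of $d$ has no atoms. To see this, suppose that $\sum_kn_k/Q_k\in\mathbb Z$ with integers $n_k=O(k^3)$. For all large $K$, the number $Q_K\sum_{k>K}n_k/Q_k$ is an integer of modulus less than $1$. So $n_k=0$ for large $k$. Thus a given value of $d$ arises from at most countably many sequences of this growth, and each sequence has conditional probability zero.

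Take independent copies $(\omega^j,U^j)$ of $(\omega,U)$, giving copies $d_j$ of $d$. Take also, independently of these and of each other,

- fair signs $\epsilon_j$,
- an integer $L\ge0$ with $\mathbb P(L=n)=2^{-n-1}$, and
- a symmetric random element $\gamma$ of $\Lambda$, with a fixed law charging every point.

We define $\mu_E$ to be the law of
$$t=\gamma+\epsilon_1d_1+\dots+\epsilon_Ld_L.\tag{4.2}$$
This measure is saturated and its set of atoms is $\Lambda$. It depends on the sequences $(v_i)$ and $(c_k)$, but Proposition 4.5 shows that $M_{\mu_E}$ does not.

### 4.2 Recovering the Banach space

Write $\mu=\mu_E$. Composition with (4.2) identifies $\mathrm L^\infty(\mu)$ with a von Neumann subalgebra of the algebra of bounded random variables. Under this identification $z_\mu=1_{\{L\ge1\}}$. For $c\in\ell^1$ put
$$\chi_c=\exp\Big(i\sum_{j=1}^L\epsilon_jX(c)(\omega^j)\Big).$$
By (2.2), $c\mapsto\chi_c$ is an injective group homomorphism.

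**Lemma 4.1.** *We have $G_\mu=\{\chi_c:c\in N\}$.*

*Proof.* For $m\in\mathbb Z$, let $t_k(m)\in(-\frac12,\frac12]$ be congruent to $m/Q_k$ modulo $1$. Put
$$\rho(m)=\sum_kt_k(m)^2,\qquad c(m)=2\pi\sum_kt_k(m)c_k\in N.$$
Both series converge absolutely, since $t_k(m)=m/Q_k$ for large $k$. We have $e_m(d)=\exp(2\pi i\sum_kt_k(m)a_k)$. Given $\omega$, the variables $a_k-X(c_k)$ are independent, centred and bounded by $\frac32$. Together with (4.1), this yields
$$\|e_m(d)-e^{iX(c(m))}\|_2^2\le9\pi^2\rho(m),\qquad|\mathbb E(e_m(d)\mid\omega)|\le e^{-\rho(m)}.\tag{4.3}$$

Let $c\in N$. For $n\ge1$, choose $k_n\ge n$ with $\|c_{k_n}-2^nc/(2\pi)\|\le1$, and put $m_n=2^{-n}Q_{k_n}$. This is an integer divisible by $Q_{k_n-1}$. So
$$t_k(m_n)=0\ \ (k<k_n),\qquad t_{k_n}(m_n)=2^{-n},\qquad0<t_k(m_n)\le2^{-n-k}\ \ (k>k_n).$$
Hence $\rho(m_n)\to0$ and $c(m_n)\to c$. By (4.3), $e_{m_n}(d)\to e^{iX(c)}$ in probability. Also, $e_{m_n}$ is eventually equal to $1$ at each point of $\Lambda$. So $e_{m_n}(t)\to\chi_c$ in probability, and the limit is a $\Lambda$-invariant function of $t$. This shows $\chi_c\in G_\mu$.

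Conversely, suppose that $e_{m_n}\to\chi\in G_\mu$ in $\mu$-measure. Then $\chi(0)=1$, so $\chi=1$ on $\Lambda$. In particular $e_{m_n}(1/Q_k)\to1$, which forces $t_k(m_n)=0$ for large $n$, for each fixed $k$.

The law of $d$ is absolutely continuous with respect to $\mu$, so $e_{m_n}(d)\to\chi(d)$ in $\mathrm L^2$. The limit does not depend on $U_1,\dots,U_K$, for any $K$. By Kolmogorov's zero-one law, applied for fixed $\omega$, it is a function of $\omega$. Thus $\mathbb E(e_{m_n}(d)\mid\omega)$ converges to a function of modulus one. Now (4.3) gives first $\rho(m_n)\to0$ and then $e^{iX(c(m_n))}\to\chi(d)$ in $\mathrm L^2$. Since
$$\|e^{iX(b)}-e^{iX(b')}\|_2^2=2-2e^{-\|b-b'\|},$$
the sequence $c(m_n)$ converges to some $c\in N$. As before, $e_{m_n}(t)\to\chi_c$. So $\chi=\chi_c$. ∎

**Lemma 4.2.** *Let $S\subset Z_\mu$ be the weak\* closure of $G_\mu$. Every element of $S$ other than $1_{\{L=0\}}$ has the form $e^{-rL}\chi_c$ with $c\in\ell^1$ and $\|q(c)\|\le r<\infty$. For every $c\in\ell^1$, the element $e^{-\|q(c)\|L}\chi_c$ belongs to $S$.*

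*Proof.* The unit ball is weak\* metrisable, so an element of $S$ is the limit of a sequence $\chi_{c^n}$ with $c^n\in N$. Passing to a subsequence, we may assume one of the following.

- $\|c^n\|\to\infty$. By Lemma 2.4 and independence of the $\omega^j$, the limit is $1_{\{L=0\}}$.
- $c^n\to c\in\ell^1$ coordinatewise and $\|c^n-c\|\to r<\infty$. For the same reasons, the limit is $e^{-rL}\chi_c$. Moreover $\|q(c)\|=\|q(c-c^n)\|\le\|c-c^n\|$, so $\|q(c)\|\le r$.

Given $c\in\ell^1$, use (Q) to find $b^n$ supported on $\{n,n+1,\dots\}$ with $q(b^n)=q(c)$ and $\|b^n\|\to\|q(c)\|$. The sequence $c^n=c-b^n$ lies in $N$ and falls under the second case, with $r=\|q(c)\|$. ∎

**Proposition 4.3.** *If $M_{\mu_E}\cong M_{\mu_F}$, then $E$ and $F$ are linearly isometric.*

*Proof.* By Lemma 4.2, the phases $s/|s|$ of those $s\in S$ that vanish almost nowhere form the group $V=\{\chi_c:c\in\ell^1\}\cong\ell^1$. The same lemma shows that
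$$e^{-\|q(c)\|}=\max\{\|z_\mu s\|_\infty:s\in S,\ s=|s|\chi_c\}.$$
So the group $V$ and the function $\chi_c\mapsto\|q(c)\|$ on it are determined by the triple $(Z_\mu,z_\mu,G_\mu)$.

Theorem 3.1 therefore gives an additive bijection of $\ell^1$ that carries the quotient seminorm of $E$ to that of $F$. It induces an additive isometric bijection $E\to F$. Such a map is real linear. ∎

### 4.3 A flexibility result

**Lemma 4.4.** *If $(x_k)$ and $(y_k)$ are recurrent sequences in the same metric space, there is a permutation $\sigma$ of the indices such that $\operatorname{dist}(x_k,y_{\sigma(k)})\le\frac14$ for all $k$ and $\sum_k\operatorname{dist}(x_k,y_{\sigma(k)})^{1/2}\le1$.*

*Proof.* At step $n\ge1$, take the first unmatched term, alternately from one sequence and the other. Match it with an unmatched term of the other sequence at distance at most $4^{-n}$. ∎

**Proposition 4.5.** *If $E$ and $F$ are linearly isometric, then $M_{\mu_E}\cong M_{\mu_F}$, for all choices made in Section 4.1.*

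*Proof.* Identify $E$ with $F$. Denote the two sets of choices by $v_i,q,N,c_k$ and $v_i',q',N',c_k'$, and the resulting measures by $\mu$ and $\mu'$.

*Step 1: matching the kernels.* Renumbering the $v_i'$ permutes the coordinates of $\ell^1$ and of $\omega$, so it does not change $\mu'$. By Lemma 4.4, we may thus assume that $\|v_i'-v_i\|\le\frac14$ and $\sum_i\|v_i'-v_i\|^{1/2}\le1$.

By (Q), there are $h_i\in\ell^1$ supported on $\{j:j>i\}$ with $q(h_i)=v_i'-v_i$ and $\|h_i\|\le2\|v_i'-v_i\|$. The operator $T\mathbf 1_i=\mathbf 1_i+h_i$ satisfies $\|T-1\|\le\frac12$ and $qT=q'$. So $T$ is invertible and $T(N')=N$. Hence $(Tc_k')$ is recurrent in $N$. Lemma 4.4 gives a permutation $\sigma$ with
$$\sum_k\|c_k-Tc'_{\sigma(k)}\|^{1/2}\le1.$$

*Step 2: coupling the digits.* On the probability space carrying $\omega$ and $U$, define
$$a'_{\sigma(k)}=\lfloor X(Tc'_{\sigma(k)})+U_k\rfloor.$$
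By Lemma 2.5, the law of $(a_k')$ is equivalent to the law of the digit sequence used to define $\mu'$. Since $U_k$ is uniform modulo $1$,
$$\mathbb P(a_k\ne a'_{\sigma(k)})\le\mathbb E\min\big(1,|X(c_k-Tc'_{\sigma(k)})|\big).$$
This is summable by (2.2). So almost surely $a_k=a'_{\sigma(k)}$ for all large $k$.

Form the sums (4.2) from independent copies of this coupling, using the same $\gamma$, $L$ and signs for both. We obtain random points
$$t=\gamma+\sum_k\frac{n_k}{Q_k},\qquad t'=\gamma+\sum_k\frac{n_k'}{Q_k}.$$
The law of $t$ is $\mu$, and the law of $t'$ is equivalent to $\mu'$. Almost surely, the integers $n_k$ and $n_k'$ are $O(k^3)$, and $n_k=n'_{\sigma(k)}$ for all large $k$. With $l_k=\min(k,\sigma(k))$, it follows that almost surely $n_k=O(l_k^3)$.

*Step 3: permuting binary digits.* For each $k$, move the last $l_k$ digits of block $k$, in order, to the last $l_k$ places of block $\sigma(k)$. Every block has at least one further place, so infinitely many places remain on both sides. Match these by any bijection. The resulting permutation of binary digits is a measure preserving automorphism $\theta$ of $(\mathbb T,\lambda)$. Off a $\Lambda$-invariant null set, two points differ by an element of $\Lambda$ exactly when they differ in finitely many digits. So $\theta$ and $\theta^{-1}$ map $\Lambda$-cosets to $\Lambda$-cosets.

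Let $x$ be uniform in $\mathbb T$ and independent of the coupling. The last $l_k$ digits of block $k$ of $x$ form an integer that is uniform in $[0,2^{l_k})$. Adding $n_k$ takes it out of this range with conditional probability at most $|n_k|2^{-l_k}$. These probabilities are summable, because $l_k$ takes each value at most twice.

So almost surely there is a finite set $K$ such that, for $k\notin K$, no overflow occurs and $n_k=n'_{\sigma(k)}$. Adding $\sum_{k\notin K}n_k/Q_k$ to $x$ then changes only the last $l_k$ digits of each block $k\notin K$. Therefore
$$\theta\Big(x+\sum_{k\notin K}\frac{n_k}{Q_k}\Big)=\theta(x)+\sum_{k\notin K}\frac{n'_{\sigma(k)}}{Q_{\sigma(k)}}.$$
We conclude that
$$\theta(x+t)\in\theta(x)+t'+\Lambda\quad\text{almost surely.}\tag{4.4}$$

The pair $(\theta(x),\theta(x+t))$ has law $(\theta\times\theta)_*\nu_\mu$. The pair $(\theta(x),\theta(x)+t')$ has a law equivalent to $\nu_{\mu'}$. Both measures are quasi-invariant under $\{0\}\times\Lambda$, and by (4.4) they have the same null sets among the sets invariant under this group. So $(\theta\times\theta)_*\nu_\mu\sim\nu_{\mu'}$. Now (2.1) and Lemma 2.2 give $M_\mu\cong M_{\mu'}$. ∎

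**Theorem 4.6.** *The measure $\mu_E$ can be chosen to depend in a Borel way on $E$. We have $M_{\mu_E}\cong M_{\mu_F}$ if and only if $E$ and $F$ are linearly isometric.*

*Proof.* The second statement combines Propositions 4.3 and 4.5.

For the first, the Kuratowski–Ryll-Nardzewski selection theorem [Kec95, Theorem 12.13] gives Borel maps $E\mapsto v_i(E)$ whose values are dense in the unit ball of $E$. We repeat each of them infinitely often. By (Q), $\operatorname{dist}(c,N)=\|\sum_ic(i)v_i(E)\|$, so the closed set $N\subset\ell^1$ is a Borel function of $E$. The selection theorem then gives a dense sequence in $N$, again Borel in $E$. We repeat each term infinitely often, and replace the $k$-th term of the resulting sequence by $0$ if its norm exceeds $k$. This gives a recurrent sequence $(c_k)$ with $\|c_k\|\le k$.

Finally, each $a_k$ depends continuously in probability on $c_k$, and the tails of the series defining $d$ are uniformly small in probability. So $\mu_E$ is a weak\* continuous function of the sequence $(c_k)$. ∎

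**Remark 4.7.** The proof of Lemma 2.2 applies to any number of generators, and Theorem 3.1 involves only the joint spectral measure. So Theorem 4.6 also holds if $\mu_E$ is given any other constant multiplicity, for instance multiplicity one.

## 5 The complexity of the classification problem

We parametrise infinite dimensional orthogonal representations of $\mathbb Z$ by the orthogonal group of real $\ell^2$, with the strong topology.

**Theorem 5.1.** *The relation $M_\pi\cong M_{\pi'}$ on orthogonal representations of $\mathbb Z$ is a complete orbit equivalence relation. So is the relation $M_\mu\cong M_{\mu'}$ on saturated measures.*

*Proof.* The algebra $M_\pi$ acts on the tensor product of the full Fock space with $\ell^2(\mathbb Z)$. It is generated by a fixed sequence of free Gaussian elements and one unitary depending continuously on $\pi$. So $\pi\mapsto M_\pi$ is Borel. The Gram–Schmidt process applied to real trigonometric polynomials produces, in a Borel way, a representation with spectral measure $\mu$ and infinite multiplicity. So the second relation reduces to the first. The first reduces to isomorphism of von Neumann algebras, and hence to an orbit relation by Theorem 2.6.

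By Theorem 4.6, linear isometry of separable Banach spaces reduces to the second relation. It is complete by Theorem 2.6. ∎

**Corollary 5.2.** *There is a Borel map $P\mapsto\mu_P$ from von Neumann algebras with separable predual to saturated measures such that $P\cong P'$ if and only if $M_{\mu_P}\cong M_{\mu_{P'}}$. The same holds for separable C\*-algebras, for countable groups, and for measure preserving transformations up to conjugacy.*

*Proof.* Each of these relations reduces to an orbit relation of a Polish group; see [ST09] and [Sab16] for the first two. ∎

Isomorphism of II$_1$ factors is not Borel [ST09], so neither is isomorphism of free Bogoljubov crossed products. Equality of measure classes, of multiplicity functions and of countable subgroups of $\mathbb T$ are Borel relations. Hence no data of this kind, assigned to $\pi$ in a Borel way, can be a complete invariant for $M_\pi$. This rules out every variant of Shlyakhtenko's question in which such data replace $\bigoplus_n\pi^{\otimes n}$.

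Theorem 5.1 also shows that the upper bound of [ST09] is attained by II$_1$ factors. In particular, the unitary group induces a complete orbit equivalence relation; compare the problem stated in [GP03].

## 6 Continuous cores of free Araki–Woods factors

Let $\mu$ be saturated. Let $\tilde\mu$ be its $\mathbb Z$-periodic lift to $\mathbb R$, multiplied by $e^{-t^2}$. We denote by $N_\mu$ the free Araki–Woods factor with spectral measure $\tilde\mu$ and infinite multiplicity, and by $\mathrm c(N_\mu)$ its continuous core. The proof below uses the matrix techniques of [Răd92, Shl98].

**Theorem 6.1.** *We have $\mathrm c(N_\mu)\cong M_\mu\mathbin{\overline\otimes}\mathcal B(\ell^2)$.*

*Proof.* The factor $N_\mu$ is generated by the modular translates of free semicircular elements $s_k$ with $\varphi(s_k\sigma_r^\varphi(s_k))=\int e^{irt}e^{-t/2}\,d\tilde\mu(t)$, up to the choice of sign convention. In the core, the $s_k$ form an $\mathrm L\mathbb R$-valued semicircular system [Shl98]. In our notation,
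$$\mathrm c(N_\mu)\cong\Phi(\mathbb R,e^{-x}dx,\tilde\nu),\tag{6.1}$$
where $\tilde\nu$ is the image of $e^{-x-t/2}\,dx\,d\tilde\mu(t)$ under $(x,t)\mapsto(x,x+t)$.

*Step 1: changing the abelian subalgebra.* Since $\tilde\mu$ has an atom at $0$, Lemma 2.3 allows us to adjoin one semicircular element whose covariance is the identity. It commutes with $\mathrm L^\infty(\mathbb R)$, and together they generate $\mathrm L^\infty(\mathbb R\times[0,1])$. By $(*)$,
$$\mathrm c(N_\mu)\cong\Phi(\mathbb R\times[0,1],\ e^{-x}dx\,dr,\ \tilde\nu\times dr\,dr').$$

Fix a measure preserving isomorphism $\beta:(\mathbb Z\times[0,1],e^{-n}dr)\to(\mathbb R,dr)$. For $x\in[0,1)$ and $n\in\mathbb Z$, send $(x+n,r)$ to $(x,e^{-x}\beta(n,r))$. This is a measure preserving isomorphism onto $(\mathbb T\times\mathbb R,\lambda\times dr)$. It carries the class of $\tilde\nu\times dr\,dr'$ to the class of $\nu_\mu\times dr\,dr'$.

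Let $w$ be the function on $\mathbb R$ equal to $w_i=2^{-|i|}$ on $[i,i+1)$. By Lemma 2.2,
$$\mathrm c(N_\mu)\cong\Phi(\mathbb T\times\mathbb R,\ \lambda\times dr,\ \nu_\mu\times w(r)w(r')\,dr\,dr').$$
The covariance here is $\eta\otimes\eta_w$, where $\eta$ is convolution by $\mu$ and $\eta_w(f)=w\int wf\,dr$.

*Step 2: finding matrix units.* By Lemma 2.3, we may adjoin an infinite system with covariance $\mathrm{id}\otimes\eta_w$. Together with $\mathrm L^\infty(\mathbb T\times\mathbb R)$, it generates $P=A\mathbin{\overline\otimes}\tilde Q$, where
$$\tilde Q=\Phi(\mathbb R,dr,w(r)w(r')\,dr\,dr').$$
The measure spaces $(\mathbb R,dr)$ and $(\mathbb R,e^{-x}dx)$ are isomorphic. So Lemma 2.2 and the analogue of (6.1) identify $\tilde Q$ with the core of the free Araki–Woods factor of a multiple of the regular representation. This core is $\mathrm L\mathbb F_\infty\mathbin{\overline\otimes}\mathcal B(\ell^2)$ by [Shl98, Theorem 4.8]; see also [Cha26, Theorem 1.2].

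The projections $1_{[i,i+1)}\in\tilde Q$ have trace one, so they are the diagonal of a system of matrix units $(f_{ij})_{i,j\in\mathbb Z}$. The corner $Q=f_{00}\tilde Qf_{00}$ is isomorphic to $\mathrm L\mathbb F_\infty$ by [Răd92]. Denote its trace by $\tau$.

*Step 3: computing the corner.* By $(*)$, the remaining generators $S_k$ form a $P$-valued semicircular system with covariance
$$a\otimes y\mapsto\operatorname{Tr}(wy)\,\eta(a)\otimes w.$$
The corner $f_{00}\mathrm c(N_\mu)f_{00}$ is generated by $A\mathbin{\overline\otimes}Q$ and the elements $S^k_{ij}=(w_iw_j)^{-1/2}f_{0i}S_kf_{j0}$. Their only non-zero $(A\mathbin{\overline\otimes}Q)$-valued cumulants are those of order two, namely
$$\mathrm E_P\big(S^k_{ij}(a\otimes y)S^{k'}_{i'j'}\big)=\delta_{kk'}\delta_{ji'}\delta_{ij'}\,\tau(y)\,\eta(a)\otimes f_{00}.$$
So the $S^k_{ii}$, together with $\sqrt2\operatorname{Re}S^k_{ij}$ and $\sqrt2\operatorname{Im}S^k_{ij}$ for $i<j$, form an $(A\mathbin{\overline\otimes}Q)$-valued semicircular system with covariance $\eta\circ\mathrm E_A$. By $(*)$, this is an $A$-valued system with covariance $\eta$, free from $A\mathbin{\overline\otimes}Q$ over $A$.

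The algebra $A\mathbin{\overline\otimes}Q$ is generated by $A$ and an infinite system whose covariance is the identity. Since $\mu$ has an atom at $0$, Lemma 2.3 and (2.1) show that the corner is isomorphic to $M_\mu$. ∎

**Corollary 6.2.** *Let $\mu,\mu'$ be saturated. Then $N_\mu\cong N_{\mu'}$ if and only if $\mu\sim\mu'$, while $\mathrm c(N_\mu)\cong\mathrm c(N_{\mu'})$ if and only if $M_\mu\cong M_{\mu'}$. In particular, isomorphism of these cores is a complete orbit equivalence relation.*

*Proof.* By [HSV19, Theorem A], if the spectral measure of a free Araki–Woods factor has a non-zero atom, the joint class of its convolution powers is an isomorphism invariant. For $N_\mu$ this is the class of $\tilde\mu$. Conversely, equivalent measures give the same representation. This proves the first statement.

The dual action scales the trace of $\mathrm c(N_\mu)$. By Theorem 6.1, all amplifications of $M_\mu$ are therefore isomorphic to $M_\mu$, and the second statement follows. The last statement follows from Theorem 5.1. ∎
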